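# Optimal Liouville theorems and blow-up rates for semilinear heat equations on metric measure spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study nonnegative solutions of $u_t=\mathcal Lu+u^p+f$, where $\mathcal L$ generates a symmetric heat kernel on a metric measure space of volume dimension $\alpha$ and walk dimension $\beta$. Below the Sobolev exponent $(\alpha+\beta)/(\alpha-\beta)_+$, we prove that for compact scale-invariant families of spaces three statements are equivalent: the elliptic Liouville theorem, the parabolic Liouville theorem, and a universal pointwise bound for all solutions. This gives the Liouville theorem and the type I blow-up rate in the whole subcritical range for the fractional Laplacian, for complete manifolds with nonnegative Ricci curvature, and for the Heisenberg group. On the Sierpiński gasket and planar carpets it gives them for every $p>1$.

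## 1. Introduction

### 1.1. The problem

A *space* is a quadruple $X=(M,d,\mu,k)$. Here $(M,d)$ is a metric space whose closed balls are compact, and $\mu$ is a Radon measure of full support. The heat kernel $k:(0,\infty)\times M\times M\to[0,\infty)$ is continuous, is symmetric, satisfies the Chapman–Kolmogorov identity, and has $\int k(t,x,y)\,d\mu(y)\le1$. We assume that its semigroup $P_t=e^{t\mathcal L}$ is strongly continuous on $L^2(\mu)$. The space is *conservative* if $P_t1=1$. We write $V(x,r)=\mu(B(x,r))$, where balls are open.

Let $p>1$, and let $f\ge0$ be a bounded Borel function on $M$. A *solution* of
$$u_t=\mathcal Lu+u^p+f \tag{1.1}$$
on $I=(T_1,T_2)$, where $-\infty\le T_1<T_2\le\infty$, is a continuous function $u:I\times M\to[0,\infty)$ such that, pointwise,
$$u(t)=P_hu(t-h)+\int_0^hP_\tau\big(u^p(t-\tau)+f\big)\,d\tau\qquad\text{whenever }[t-h,t]\subset I. \tag{1.2}$$
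No growth condition is imposed. An *entire solution* is a solution with $I=\mathbb R$ and $f=0$. A *steady state* is an entire solution independent of $t$.

Falconer, Hu and Sun [FHS] studied when (1.1) has bounded global solutions, assuming two-sided bounds on $k$. Such Fujita-type questions have since been answered in great generality [GHHS, MP, QS]. Those results decide whether solutions blow up, but not how large an arbitrary solution can be. We prove the *universal bound*
$$u(t,x)\le C\,\Theta(t),\qquad \Theta(t):=(t-T_1)^{-\frac1{p-1}}+(T_2-t)^{-\frac1{p-1}}+\|f\|_\infty^{1/p}, \tag{1.3}$$
with $C$ independent of $u$, $f$ and $I$. A term with an infinite endpoint is read as zero.

The bound (1.3) has three immediate consequences.

* Every entire solution is zero. This is the *parabolic Liouville theorem*.
* Every blow-up is of *type I*: $\|u(t)\|_\infty=O((T_2-t)^{-1/(p-1)})$, the rate of the equation $u'=u^p$.
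* Every solution on $(0,\infty)$ satisfies $u\le C(t^{-1/(p-1)}+\|f\|_\infty^{1/p})$, whatever its initial data.

### 1.2. Results

Put $p_S(\alpha,\beta)=(\alpha+\beta)/(\alpha-\beta)$ if $\alpha>\beta$, and $p_S(\alpha,\beta)=\infty$ otherwise.

**Theorem A (fractional Laplacian).** *Let $N\ge1$, $0<s<1$, $\mathcal L=-(-\Delta)^s$ and $1<p<p_S(N,2s)$.*

1. *On $\mathbb R^N$, and on a half-space with zero exterior condition, (1.3) holds with $C=C(N,s,p)$.*
2. *On a bounded $C^{1,1}$ domain $\Omega$ with zero exterior condition, every solution satisfies $u\le C(\Omega,s,p)(1+\Theta)$.*

**Theorem B (manifolds and the Heisenberg group).**

1. *Let $M$ be a complete connected $N$-dimensional Riemannian manifold with $\mathrm{Ric}\ge-\lambda$, where $\lambda\ge0$. Let $\mathcal L=\Delta$ and $1<p<p_S(N,2)$. Every solution, and in particular every nonnegative classical solution, satisfies*
$$u\le C(N,p)\big(\lambda^{1/(p-1)}+\Theta\big).$$
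*Thus there is no nonzero entire solution if $\mathrm{Ric}\ge0$.*
2. *For the sub-Laplacian on the Heisenberg group $\mathbb H^N$, (1.3) holds for $1<p<p_S(2N+2,2)$.*

The exponents are optimal: when $p=p_S<\infty$, the standard bubbles are positive steady states on $\mathbb R^N$ and on $\mathbb H^N$.

For general spaces we use the volume condition
$$V(x,R)\le A(R/r)^\alpha V(x,r)\qquad(0<r\le R). \tag{V}$$
With $d=d(x,y)$ and $\kappa>0$, define
$$\Phi_\kappa(r^\beta,x,y)=\frac1{V(x,r+d)}\Big(1+\frac dr\Big)^{-\kappa}.$$
We consider two kinds of two-sided bounds, with positive constants, for all $r>0$ and $x,y\in M$:
$$\frac{A^{-1}}{V(x,r)}e^{-c_1(d/r)^\gamma}\le k(r^\beta,x,y)\le\frac A{V(x,r)}e^{-c_2(d/r)^\gamma}, \tag{G}$$
$$A^{-1}\Phi_\kappa\le k\le A\Phi_\kappa. \tag{P}$$
When $V(x,r)\asymp r^\alpha$, these are the Gauss-type and the integrable Cauchy-type bounds of [FHS].

**Theorem C (general spaces).** *Let $X$ be conservative and satisfy (V) and either (G) or (P).*

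1. *If $\alpha\le\beta$, then (1.3) holds for every $p>1$.*
2. *If $\alpha>\beta$, there is $p_0>\alpha/(\alpha-\beta)$ such that (1.3) holds for $1<p<p_0$.*

*The number $p_0$ depends only on the constants in the hypotheses, and $C$ depends only on these and $p$. The threshold $\alpha/(\alpha-\beta)$ cannot be raised independently of those constants: for every $N\ge3$ and $p>N/(N-2)$, some such space with $(\alpha,\beta)=(N,2)$ has a positive bounded steady state.*

Part 1 covers the Sierpiński gasket and the planar carpets [BP, BB]. The theorem also covers stable-like operators on fractals [CK] and symmetric uniformly elliptic divergence-form operators with measurable coefficients. Along the way, Proposition 6.3 settles for these kernels the two critical cases left open in [FHS].

All three theorems follow from one equivalence, Theorem D in Section 2.

### 1.3. Previous results

For the Laplacian on $\mathbb R^N$, the elliptic Liouville theorem is due to Gidas and Spruck [GS]. Bidaut-Véron [BV] proved the parabolic one for $p<N(N+2)/(N-1)^2$. Poláčik, Quittner and Souplet [PQS] showed that it implies universal bounds. Quittner [Q] reached the full range $p<p_S$, using the Giga–Kohn monotonicity formula. Very recently Guo, Ouyang and Xie [GOX] proved the optimal theorem for $(\partial_t-\Delta)^su=u^p$ on $\mathbb R^N$ by a simpler method, based on the local energy of a weighted extension. Their equation is different from the one in Theorem A.

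For $u_t+(-\Delta)^su=u^p$, the Liouville theorem for $p\le1+2s/N$ follows from Sugitani's work [Su]. Ferreira and de Pablo [FP] obtained the type I rate when $p<1+2s/N$ or the solution increases in time. A monotonicity formula is known for $s=1/2$ under further restrictions [DSWW]. The general type I bound is still treated as conditional in [MT].

On manifolds with $\mathrm{Ric}\ge0$, the Liouville theorem was known in Bidaut-Véron's range (see [CM]), and for bounded time-monotone solutions when $N\ge5$ [CCM]. Song and Wu [SW] record the full subcritical range as unsolved.

To our knowledge, Theorems A–D are new in the stated ranges, apart from the Euclidean Laplacian.

### 1.4. Method

For a bounded entire solution we prove two inequalities between mean squares over cylinders of radius $R\ge1$:
$$\|u^p\|_R^2\le C\big(1+\|u_t\|_R^2\big),\qquad \|u_t\|_R^2\le CR^{-\sigma}\big(1+\|u^p\|_R^2\big).$$
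For large $R$ they give a bound independent of $u$, and scaling then forces $u=0$.

The first inequality rests on an observation of Quittner [Q]: if there are no steady states, $u_t$ cannot be small near a peak of $u$. The plan of combining such an estimate with a local energy inequality also appears in [GOX].

The main new ingredient is the proof of the second inequality. In our setting there need be no gradient, chain rule, extension problem or smooth cutoff function. We use instead a commutator estimate for $\partial_t(\partial_t+1-\mathcal L)^{-1}$, which needs only doubling and an upper bound on $k$. Nonlocal tails are controlled by a Harnack-type inequality in time, related to the one in [FHS].

## 2. The general theorem

Fix $\alpha,\beta>0$ and put $a=\beta/(p-1)$, so that $a+\beta=ap$. Besides (V), we use the following conditions, with constants $A,\kappa,\Lambda>0$:
$$k\le A\Phi_\kappa, \tag{U}$$
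$$k(\tau,x,y)\le A\,k(\tau+\Lambda r^\beta,x,y)\qquad\text{if }0<\tau<r^\beta\text{ and }d(x,y)>r. \tag{T}$$

**Rescaling.** For $r,c>0$ let
$$X_{r,c}=\big(M,\ d/r,\ \mu/c,\ c\,k(r^\beta t,x,y)\big).$$
Conditions (V), (U), (T), (G) and (P) are invariant under rescaling. If $u$ is a solution on $X$, then $r^au(t_0+r^\beta t,x)$ is a solution on $X_{r,c}$ with source $r^{ap}f$. A pointed space $(X,o)$ is *normalized* if $V(o,1)=1$.

**Convergence.** We write $(X_n,o_n)\to(X,o)$ if all the spaces embed isometrically in one metric space $Z$ with compact closed balls, in such a way that:

* $o_n\to o$, every point of $M$ is a limit of points $x_n\in M_n$, and every cluster point of a sequence $x_n\in M_n$ lies in $M$;
* $\mu_n\to\mu$ vaguely, that is, against $C_c(Z)$;
* $k_n(t_n,x_n,y_n)\to k(t,x,y)$ whenever $t_n\to t>0$, $x_n\to x$ and $y_n\to y$.

Likewise, functions $F_n$ on $\mathbb R\times M_n$ *converge* to $F$ if $F_n(z_n)\to F(z)$ whenever $z_n\to z$. By the usual subsequence arguments, $F$ is then continuous, and the difference between $F_n$ and any continuous extension of $F$ tends to zero locally uniformly. Hence integrals of such functions over a fixed compact support pass to the limit along vaguely convergent measures.

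**Definition.** A family $\mathcal X$ of spaces, taken up to isomorphism, is *admissible* if:

* its members satisfy (V), (U) and (T) with common constants;
* it is closed under rescaling;
* every sequence of normalized pointed members has a subsequence converging to a pointed member.

**Theorem D.** *Let $\mathcal X$ be admissible and $1<p<p_S(\alpha,\beta)$. The following are equivalent.*

*(a) No member of $\mathcal X$ has a nonzero bounded steady state.*

*(b) No member of $\mathcal X$ has a nonzero entire solution.*

*(c) The bound (1.3) holds on all members of $\mathcal X$, with $C=C(\mathcal X,p)$.*

*Suppose these hold. Let $\mathcal Y$ be a family of spaces satisfying (T) for $r\le1$ with common constants. Suppose that every normalized pointed sequence $((Y_n)_{r_n,c_n},o_n)$ with $Y_n\in\mathcal Y$ and $r_n\to0$ has a subsequence converging to a member of $\mathcal X$. Then all solutions on members of $\mathcal Y$ satisfy*
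$$u\le C(\mathcal Y,p)(1+\Theta). \tag{2.1}$$

**Conventions.** For $z=(t,x)$ and $z'=(t',x')$ put
$$\rho(z,z')=\max\{|t-t'|^{1/\beta},d(x,x')\},\qquad Q(z,R)=\{z':\rho(z,z')<R\}.$$
Space-time integrals are taken with respect to $dt\,d\mu$. The measure of a cylinder is $|Q(z,R)|=2R^\beta V(x,R)$, so (V) gives
$$|Q(z,R)|\le A(R/r)^{\alpha+\beta}|Q(z,r)|\qquad(0<r\le R). \tag{2.2}$$
Subcriticality enters only through the equivalence
$$p<p_S(\alpha,\beta)\iff 2ap>\alpha+\beta. \tag{2.3}$$

In proving Theorem D we assume $\beta\ge1$, so that $\rho$ is a metric. If $\beta<1$, replace $(d,\alpha,\beta,\kappa)$ by $(d^\beta,\alpha/\beta,1,\kappa/\beta)$. This preserves the hypotheses up to the value of $A$, and changes neither $p_S$ nor the solutions. Lemmas 3.1–3.3, 4.1 and 4.2 do not use the assumption $\beta\ge1$.

Constants $C,c>0$ may change from line to line. In the estimates of Sections 3–5 they do not depend on the solution.

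## 3. Localization and compactness

The first lemma is the classical Kaplan–Weissler estimate [W].

**Lemma 3.1.** *Let $u$ be a solution on $I$, and let $h,h'>0$ with $[t-h',t+h]\subset I$. Then*
$$\int_0^{h'}P_{\tau+h}u^p(t-\tau)\,d\tau\le P_hu(t)\le((p-1)h)^{-1/(p-1)}.$$

*Proof.* The first inequality follows by applying $P_h$ to (1.2).

For the second, fix $x$ and put $y(\xi)=P_{h-\xi}u(t+\xi)(x)$ for $0\le\xi\le h$. By (1.2),
$$y(\xi)=y(0)+\int_0^\xi P_{h-\tau}\big(u^p(t+\tau)+f\big)(x)\,d\tau,$$
and $y(h)=u(t+h,x)<\infty$. So $y$ is absolutely continuous, and $y'\ge y^p$ almost everywhere by Jensen's inequality. If $y(0)>0$, integration gives $y(0)^{1-p}\ge(p-1)h$. ∎

**Lemma 3.2.** *Suppose that (T) holds for a given $r$, and that $[t-r^\beta,t+\Lambda r^\beta]\subset I$. Let $\chi:M\to[0,1]$ be Borel, with $\chi(y)=1$ when $d(x,y)\le r$. Then*
$$0\le u(t,x)-\int_0^{r^\beta}P_\tau\big(\chi u^p(t-\tau)\big)(x)\,d\tau\le C_0r^{-a}+r^\beta\|f\|_\infty,$$
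*where $C_0=(1+A\Lambda^{-1/(p-1)})(p-1)^{-1/(p-1)}$.*

*Proof.* Use (1.2) with $h=r^\beta$. Lemma 3.1 bounds $P_hu(t-h)$, and the source contributes at most $r^\beta\|f\|_\infty$. By (T), the remaining term satisfies
$$\int_0^{r^\beta}P_\tau\big((1-\chi)u^p(t-\tau)\big)(x)\,d\tau\le A\int_0^{r^\beta}P_{\tau+\Lambda r^\beta}u^p(t-\tau)(x)\,d\tau.$$
Lemma 3.1 bounds this too. ∎

**Lemma 3.3.** *Let $(X_n,o_n)\to(X,o)$ and $R_n\to\infty$. Suppose that $X_n$ satisfies (T) for $r\le R_n$, with common constants. Let $u_n$ be a solution on $(-R_n^\beta,R_n^\beta)\times M_n$ with exponent $p_n\to p>1$ and source $f_n$, where $\|f_n\|_\infty\to0$. Suppose that $u_n\le H$ on $Q_n=Q((0,o_n),R_n)$, for a fixed $H$. Then a subsequence converges to an entire solution $u\le H$ on $X$.*

*Proof.* The measures $\nu_n=1_{Q_n}u_n^{p_n}\,dt\,d\mu_n$ have uniformly bounded densities. Along a subsequence they converge vaguely on $\mathbb R\times Z$ to $g\,dt\,d\mu$, where $g\ge0$ is bounded and Borel. Define
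$$u(t,x)=\int_0^\infty P_\tau g(t-\tau)(x)\,d\tau\in[0,\infty].$$

Let $(t_n,x_n)\to(t,x)$ and $r>0$. Choose $\chi_r\in C_c(Z)$ with values in $[0,1]$ and equal to $1$ on the ball of radius $2r$ about $x$. We claim that
$$\int_0^{r^\beta}P^{(n)}_\tau\big(\chi_ru_n^{p_n}(t_n-\tau)\big)(x_n)\,d\tau\longrightarrow J_r:=\int_0^{r^\beta}P_\tau\big(\chi_rg(t-\tau)\big)(x)\,d\tau.$$
To see this, insert a cutoff $\psi(\tau)$, where $\psi\in C_c(0,r^\beta)$ and $0\le\psi\le1$. The convergence then follows from that of $k_n$ and $\nu_n$. Removing the cutoff changes each side by at most a fixed multiple of $\int_0^{r^\beta}(1-\psi)$, which can be made arbitrarily small.

Lemma 3.2 now gives $J_r\le H$ and
$$\limsup_n|u_n(t_n,x_n)-J_r|\le C_0r^{-a}.$$
Since $J_r\to u(t,x)$ as $r\to\infty$, the functions $u_n$ converge to $u$. Thus $u$ is continuous, $u\le H$, and $\nu_n\to u^p\,dt\,d\mu$. Hence $g=u^p$ almost everywhere and
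$$u(t)=\int_0^\infty P_\tau u^p(t-\tau)\,d\tau.$$
Splitting this integral at $\tau=h$ gives (1.2) with $f=0$. ∎

The natural length scale of $u$ at $z$ is $\ell(z)=u(z)^{-1/a}\in(0,\infty]$. Call $z$ a *$K$-peak* if $u(z)>0$, the cylinder $Q(z,K\ell(z))$ lies in $I\times M$, and $\ell\ge\ell(z)/2$ on this cylinder. The last condition says that $u\le2^au(z)$ there.

The next lemma is the doubling lemma of [PQS].

**Lemma 3.4.** *Suppose that $u(z)>0$ and $\{\rho(z,\cdot)\le2K\ell(z)\}\subset I\times M$. Then there is a $K$-peak $z'$ with $\ell(z')\le\ell(z)$ and $\rho(z,z')\le2K\ell(z)$.*

*Proof.* Start from $z_0=z$. If $z_j$ is not a $K$-peak, choose $z_{j+1}\in Q(z_j,K\ell(z_j))$ with $\ell(z_{j+1})<\ell(z_j)/2$. All these cylinders lie in the compact set $\{\rho(z,\cdot)\le2K\ell(z)\}$. Since $u$ is bounded there, the process stops. ∎

## 4. An energy inequality from the heat kernel

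In this section $X$ satisfies (V) and (U). For $R>0$ put
$$\|g\|_R^2=\sup_z\frac1{|Q(z,R)|}\int_{Q(z,R)}g^2.$$

We use the following consequence of doubling. A ball of radius $R'\ge R$ can be covered by balls of radius $R$ whose measures sum to at most $C$ times its own. Indeed, centre them at a maximal $R$-separated subset; the balls of radius $R/2$ are then disjoint. The same holds for cylinders, so
$$\|g\|_{R'}\le C\|g\|_R\qquad(R'\ge R). \tag{4.1}$$

**Lemma 4.1.** *Let $\sigma>0$ and $\mathcal A_th(x)=\int\Phi_\sigma(t,x,y)h(y)\,d\mu(y)$. For $h\ge0$ put*
$$[h]_R=\sup_x\frac1{V(x,R)}\int_{B(x,R)}h\,d\mu.$$
*Then $\mathcal A_t1\le C$ and $[\mathcal A_th]_R\le C[h]_R$, with $C$ independent of $t$ and $R$.*

*Proof.* Let $m_bh(x)$ be the average of $h$ over $B(x,b)$, and let $t=r^\beta$. Splitting $M$ according to $2^{j-1}\le1+d/r<2^j$ gives
$$\mathcal A_th\le C\sum_{j\ge1}2^{-j\sigma}m_{2^jr}h.$$
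This proves the first claim. For the second, it suffices to show that $[m_bh]_R\le C[h]_R$ for all $b>0$.

If $b\ge R$, covering gives $m_bh\le C[h]_R$ pointwise. If $b<R$, note that $V(y,b)\le CV(x,b)$ when $d(x,y)<b$. Fubini's theorem then gives
$$\int_{B(x_0,R)}m_bh\,d\mu\le C\int_{B(x_0,2R)}h\,d\mu\le CV(x_0,R)[h]_R.\qquad∎$$

That bounds on a heat kernel pass to its time derivative is a familiar principle; see Davies [D]. We need the following form.

**Lemma 4.2.** *The kernel is smooth in $t$, and $|\partial_tk|\le Ct^{-1}\Phi_{\kappa/2}$.*

*Proof.* Fix $x,y$ and $t=r^\beta$. Put $b=1+d/r$, $W=V(x,r+d)$ and $\phi(\tau)=k(\tau,x,y)$. For $\tau>t/2$,
$$\phi(\tau)=\big\langle P_{\tau-t/2}\,k(t/4,x,\cdot),\,k(t/4,y,\cdot)\big\rangle.$$
By the spectral theorem, $\phi$ is smooth there. Together with (U) and (V), it also gives, on $[t,2t]$,
$$|\phi^{(m)}|\le C_mt^{-m}\big(k(t/2,x,x)\,k(t/2,y,y)\big)^{1/2}\le C_mt^{-m}W^{-1}b^\alpha.$$
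On the same interval, $|\phi|\le CW^{-1}b^{-\kappa}$ by (U).

For $m\ge2$, Taylor's formula and the equivalence of norms on polynomials give
$$|\phi'(t)|\le C_m\Big(h^{-1}\sup_{[t,t+h]}|\phi|+h^{m-1}\sup_{[t,t+h]}|\phi^{(m)}|\Big).$$
Take $h=tb^{-\kappa/2}$ and an integer $m\ge2+2\alpha/\kappa$. ∎

**Proposition 4.3.** *Let $\sigma=\min\{1,\kappa/4\}$. Every bounded entire solution $u$ is $C^1$ in $t$, has $u_t$ bounded, and satisfies*
$$\|u_t\|_R^2\le CR^{-\sigma}\|u^p+u\|_R^2\qquad(R\ge1).$$

*Proof.* **Step 1: the operator $D$.** Let $S_\tau=e^{-\tau}P_\tau$, and let $S'_\tau$ be the operator with kernel $\partial_\tau(e^{-\tau}k)$. By Lemma 4.2,
$$|\partial_\tau(e^{-\tau}k)|\le Ce^{-\tau}(1+\tau^{-1})\Phi_{\kappa/2}. \tag{4.2}$$
By Lemma 4.1, the norm of $S'_\tau$ on bounded functions is therefore at most $Ce^{-\tau}(1+\tau^{-1})$.

For a bounded function $g$ on $\mathbb R\times M$ set
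$$Gg(t)=\int_0^\infty S_\tau g(t-\tau)\,d\tau.$$
On bounded functions we have
$$\|S_{\tau+h}-S_\tau\|\le Ce^{-\tau}\min\{1,h(1+\tau^{-1})\}\le Ch^{1/2}e^{-\tau}(1+\tau^{-1})^{1/2}.$$
The right side is integrable in $\tau$, so $Gg$ is uniformly $\frac12$-Hölder in $t$.

Let $\mathcal H$ be the class of bounded continuous functions that are uniformly $\frac12$-Hölder in $t$. For $g\in\mathcal H$ and $\varepsilon>0$,
$$\partial_t\int_\varepsilon^\infty S_\tau g(t-\tau)\,d\tau=S_\varepsilon g(t-\varepsilon)+\int_\varepsilon^\infty S'_\tau g(t-\tau)\,d\tau. \tag{4.3}$$
Since $\int_\varepsilon^\infty S'_\tau\,d\tau=-S_\varepsilon$, the right side equals
$$S_\varepsilon\big[g(t-\varepsilon)-g(t)\big]+\int_\varepsilon^\infty S'_\tau\big[g(t-\tau)-g(t)\big]\,d\tau.$$
This converges uniformly as $\varepsilon\to0$. Hence $Gg$ is $C^1$ in $t$, and $Dg:=\partial_tGg$ is bounded.

Now multiply (1.2) by $e^{-h}$ and integrate over $h>0$. This gives $u=Gg$ with
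$$g=u^p+u.$$
Thus $u\in\mathcal H$, so $g\in\mathcal H$, and $u_t=Dg$.

**Step 2: an identity.** If $v\in\mathcal H$ has compact support, then
$$\int(Dv)^2=\int v\,Dv. \tag{4.4}$$
To prove this, take the Fourier transform in $t$ and the spectral resolution of $-\mathcal L$. Then $G$ becomes multiplication by $(i\omega+1+\lambda)^{-1}$, where $\omega\in\mathbb R$ and $\lambda\ge0$. So $Gv\in H^1(\mathbb R;L^2(\mu))$, and its weak time derivative agrees almost everywhere with $Dv$. The multiplier of $D$ is
$$m=\frac{i\omega}{i\omega+1+\lambda},\qquad\text{and}\qquad \operatorname{Re}m=|m|^2.$$
Plancherel's theorem gives (4.4).

**Step 3: the commutator.** Fix $z_0=(t_0,x_0)$ and $R\ge1$. Choose $\psi\in C_c^1(-2,2)$ with $0\le\psi\le1$ and $\psi=1$ on $[-1,1]$. Put
$$\eta(t,x)=\psi\Big(\frac{t-t_0}{R^\beta}\Big)\,\psi\Big(\frac{d(x,x_0)}R\Big),\qquad E=D(\eta g)-\eta\,Dg.$$
Then $\eta=1$ on $Q(z_0,R)$, and $\eta$ is supported in $Q(z_0,2R)$. Since $\sigma\le1\le\beta$,
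$$|\eta(t-\tau,y)-\eta(t,x)|\le C\min\Big\{1,\frac{\tau^{1/\beta}+d}R\Big\}\le CR^{-\sigma}\tau^{\sigma/\beta}\Big(1+\frac d{\tau^{1/\beta}}\Big)^\sigma. \tag{4.5}$$

Apply (4.3) to $\eta g$, and subtract $\eta$ times (4.3) for $g$. Each kernel is then multiplied by the difference estimated in (4.5). The term containing $S_\varepsilon$ is $O(\varepsilon^{\sigma/\beta})$, by (U) and Lemma 4.1. Let $\varepsilon\to0$, and use (4.2) and $\kappa/2-\sigma\ge\sigma$. We obtain
$$|E(t)|\le CR^{-\sigma}\int_0^\infty q(\tau)\,\mathcal A_\tau g(t-\tau)\,d\tau,\qquad q(\tau)=e^{-\tau}(1+\tau^{-1})\tau^{\sigma/\beta}.$$
The function $q$ is integrable and $\mathcal A_\tau1\le C$. So the Cauchy–Schwarz inequality gives
$$E(t)^2\le CR^{-2\sigma}\int_0^\infty q(\tau)\,\mathcal A_\tau\big(g^2(t-\tau)\big)\,d\tau.$$
Average this over any cylinder of radius $R$. For each $\tau$, the time average $h$ of $g^2(\cdot-\tau)$ satisfies $[h]_R\le\|g\|_R^2$. Lemma 4.1 therefore yields
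$$\|E\|_R\le CR^{-\sigma}\|g\|_R. \tag{4.6}$$

**Step 4: conclusion.** Let $F(u)=u^{p+1}/(p+1)+u^2/2$. Then $\partial_tF(u)=gu_t$ and $0\le F(u)\le ug\le g^2$.

Apply (4.4) to $v=\eta g$, write $D(\eta g)=\eta u_t+E$, and integrate by parts in $t$:
$$\int\big(D(\eta g)\big)^2=-\int F(u)\,\partial_t(\eta^2)+\int\eta gE.$$
By (2.2), (4.1) and (4.6), the right side is at most $C(R^{-\beta}+R^{-\sigma})|Q(z_0,R)|\,\|g\|_R^2$.

On $Q(z_0,R)$ we have $u_t=D(\eta g)-E$. Using (4.6) once more, we conclude that
$$\int_{Q(z_0,R)}u_t^2\le CR^{-\sigma}|Q(z_0,R)|\,\|g\|_R^2.$$
Take the supremum over $z_0$. ∎

## 5. Proof of Theorem D

The implications (c) ⇒ (b) ⇒ (a) are immediate. Assume (a) throughout this section.

**Lemma 5.1.** *There is $K=K(\mathcal X,p)\ge1$ with the following property. If $u$ is a bounded entire solution on a member of $\mathcal X$, $z$ is a $K$-peak, and $r=\ell(z)$, then*
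$$\int_{Q(z,Kr)}u_t^2\ge K^{-1}r^{-2ap}|Q(z,r)|.$$

*Proof.* The inequality is invariant under rescaling. If it fails for each $K=n$, we obtain normalized members $(X_n,o_n)$ and bounded entire solutions $u_n$ such that, with $Q_n=Q((0,o_n),n)$,
$$u_n(0,o_n)=1,\qquad u_n\le2^a\ \text{ on }Q_n,\qquad\int_{Q_n}(\partial_tu_n)^2\le\frac2n.$$
By admissibility and Lemma 3.3, a subsequence converges to a bounded entire solution $u$ on a member of $\mathcal X$, with $u(0,o)=1$.

Let $t_1<t_2$, and let $\chi\in C_c(Z)$ with $0\le\chi\le1$. For large $n$,
$$\int\chi\,|u_n(t_2)-u_n(t_1)|^2\,d\mu_n\le\frac{2(t_2-t_1)}n.$$
Passing to the limit shows that $u(t_2)=u(t_1)$, since $u$ is continuous and $\mu$ has full support. So $u$ is a nonzero bounded steady state, contrary to (a). ∎

**Proposition 5.2.** *Every bounded entire solution on a member of $\mathcal X$ satisfies*
$$\|u^p\|_R^2\le C\big(1+\|u_t\|_R^2\big)\qquad(R\ge1),$$
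*with $C=C(\mathcal X,p)$.*

*Proof.* Let $K$ be as in Lemma 5.1, and fix $z_0$. Let $\mathcal P$ be the set of $3K$-peaks $z'\in Q(z_0,7KR)$ with $\ell(z')\le1$.

The Vitali covering lemma gives at most countably many points $z_i\in\mathcal P$ $(i\ge1)$, with $r_i=\ell(z_i)$, such that:

* the cylinders $Q(z_i,Kr_i)$ are disjoint;
* for each $z'\in\mathcal P$, the cylinder $Q(z',K\ell(z'))$ meets some $Q(z_i,Kr_i)$ with $\ell(z')\le2r_i$.

For such a pair we have $\rho(z',z_i)<3Kr_i$. Since $z_i$ is a $3K$-peak, it follows that $r_i\le2\ell(z')$.

Let $z\in Q(z_0,R)$ with $u(z)\ge1$. Lemma 3.4 gives a $3K$-peak $z'$ with $\ell(z')\le\ell(z)\le1$ and $\rho(z,z')\le6K\ell(z)$. Thus $z'\in\mathcal P$. For the corresponding index $i$,
$$r_i\le2\ell(z),\qquad\rho(z,z_i)\le12K\ell(z).$$
Since $u^{2p}=\ell^{-2ap}$, we have shown that, on all of $Q(z_0,R)$,
$$u^{2p}(z)\le1+(14K)^{2ap}\sum_i\big(r_i+\rho(z,z_i)\big)^{-2ap}. \tag{5.1}$$

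By dyadic decomposition, (2.2) and the subcriticality condition (2.3),
$$\int_{\mathbb R\times M}\big(r_i+\rho(\cdot,z_i)\big)^{-2ap}\le\sum_{j\ge0}(2^jr_i)^{-2ap}|Q(z_i,2^{j+1}r_i)|\le Cr_i^{-2ap}|Q(z_i,r_i)|.$$
Each $z_i$ is in particular a $K$-peak. By Lemma 5.1, the last expression is at most $C\int_{Q(z_i,Kr_i)}u_t^2$. These cylinders are disjoint and lie in $Q(z_0,8KR)$. Integrating (5.1) therefore gives
$$\int_{Q(z_0,R)}u^{2p}\le|Q(z_0,R)|+C\int_{Q(z_0,8KR)}u_t^2.$$
Now use (2.2) and (4.1). ∎

**Bounded entire solutions vanish.** Let $u$ be a bounded entire solution on a member of $\mathcal X$. Since $u\le1+u^p$, Propositions 4.3 and 5.2 give
$$\|u^p\|_R^2\le C+CR^{-\sigma}\|u^p\|_R^2\qquad(R\ge1).$$
Choose $R_0=R_0(\mathcal X,p)\ge1$ with $CR_0^{-\sigma}\le\frac12$. As $u$ is bounded, the last term can be absorbed, and $\|u^p\|_{R_0}^2\le2C$.

This bound also holds for every rescaling of $u$. Hence, for fixed $z$ and all $r\ge1$,
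$$\int_{Q(z,R_0r)}u^{2p}\le Cr^{-2ap}|Q(z,R_0r)|\le C|Q(z,1)|\,r^{\alpha+\beta-2ap}.$$
By (2.3), the right side tends to zero as $r\to\infty$. So $u=0$.

**Proof of (c).** We follow the rescaling argument of [PQS]. If (c) fails, there are solutions $u_n$ on members of $\mathcal X$, with intervals $I_n$ and sources $f_n$, and points $z_n=(t_n,x_n)$ with $u_n(z_n)>n\,\Theta_n(t_n)$. With $\ell_n=u_n(z_n)^{-1/a}$, this implies
$$\ell_n^{-\beta}\operatorname{dist}(t_n,\partial I_n)\to\infty,\qquad\ell_n^{ap}\|f_n\|_\infty\to0.$$
Choose $K_n\to\infty$ slowly enough that Lemma 3.4 applies at $z_n$. It gives $K_n$-peaks $z_n'$ with length scales $r_n\le\ell_n$.

Rescale by $r_n$, move $z_n'$ to $(0,o_n)$, and normalize the measure. The rescaled solutions equal $1$ at $(0,o_n)$ and are at most $2^a$ on $Q((0,o_n),K_n)$. Their sources tend to zero uniformly. Admissibility and Lemma 3.3 produce a nonzero bounded entire solution on a member of $\mathcal X$, which we have just excluded.

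**Proof of (2.1).** Repeat this argument with $u_n(z_n)>n(1+\Theta_n(t_n))$. Now $r_n\to0$. The rescaled spaces therefore subconverge to a member of $\mathcal X$, and they satisfy (T) for $r\le1/r_n$. Lemma 3.3, with $R_n=\min\{K_n,1/r_n\}$, gives the same contradiction. ∎

## 6. Spaces with two-sided bounds

Let $\mathcal X$ be the family of all conservative spaces satisfying (V) and (G) with fixed constants, or the corresponding family for (P).

**Lemma 6.1.** *The members of $\mathcal X$ satisfy (U) and (T). Moreover, there are $\theta,C>0$ such that*
$$|P_tg(x)-P_tg(x')|\le C\|g\|_\infty\big(d(x,x')/t^{1/\beta}\big)^\theta. \tag{6.1}$$
*All constants are uniform over $\mathcal X$.*

*Proof.* Condition (U) is part of (P), and follows from (G) and (V).

For (T), let $\tau=b^\beta<r^\beta$ and $d>r$. Under (P),
$$k(\tau,x,y)\le CV(x,d)^{-1}(r/d)^\kappa\le Ck(\tau+r^\beta,x,y).$$
Under (G),
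$$k(\tau,x,y)\le\frac{C(r/b)^\alpha}{V(x,r)}e^{-c_2(d/b)^\gamma}\le\frac C{V(x,r)}e^{-\frac{c_2}2(d/r)^\gamma}.$$
This is at most $Ck(\tau+\Lambda r^\beta,x,y)$ once $c_1\Lambda^{-\gamma/\beta}\le c_2/2$.

Estimates like (6.1) are well known; we give a short coupling proof. Let $\delta=d(x,x')>0$ and $h=\delta^\beta$. By the lower bound on $k$, the probability measures $k(h,x,\cdot)\mu$ and $k(h,x',\cdot)\mu$ have a common part of mass at least some fixed $c_0\in(0,1)$. Let $\pi$ be a coupling of the two remainders. Its mass is at most $1-c_0$, and by (U) and Lemma 4.1,
$$\int\big(d(y,y')/\delta\big)^{\kappa/2}\,d\pi\le C.$$
By Hölder's inequality, a sufficiently small fixed $\theta>0$ then satisfies
$$2^{\theta/\beta}\int\big(d(y,y')/\delta\big)^\theta\,d\pi\le1-c_0/2.$$

Let $|g|\le1$ and $\varepsilon>0$. Let $L\le2/\varepsilon$ be the least constant such that, for all $t,x,x'$,
$$|P_tg(x)-P_tg(x')|\le L\big(\varepsilon+(d(x,x')/t^{1/\beta})^\theta\big).$$
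If $h\le t/2$, the left side is at most
$$\int|P_{t-h}g(y)-P_{t-h}g(y')|\,d\pi\le(1-c_0/2)L\big(\varepsilon+(\delta/t^{1/\beta})^\theta\big).$$
If $h>t/2$, it is at most $2\le2^{1+\theta/\beta}(\delta/t^{1/\beta})^\theta$. Hence $L\le2^{1+\theta/\beta}$. Let $\varepsilon\to0$. ∎

**Lemma 6.2.** *The family $\mathcal X$ is admissible.*

*Proof.* Only compactness remains to be shown. Take a sequence of normalized pointed members. By (V) and Gromov's compactness theorem, a subsequence of the underlying metric measure spaces converges in a common space $Z$. The limit measure has full support, because (V) bounds the measures of balls from below locally uniformly.

The kernels are locally uniformly bounded, by (U). They are locally equicontinuous, by Lemma 4.2 and by (6.1) applied to $g=k_n(t,\cdot,y)$. By the Arzelà–Ascoli argument, a further subsequence converges to a continuous symmetric kernel $k$.

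For fixed $x,y$, condition (V) and the two-sided bounds pass to the limit for all but countably many radii. They then hold for all radii, by left continuity of $V(x,\cdot)$.

By (U) and Lemma 4.1,
$$\int_{d(x,y)>R}k_n(r^\beta,x,y)\,d\mu_n(y)\le C(r/R)^{\kappa/2}.$$
Together with $\sup_yk_n(r^\beta,x,y)\le C/V_n(x,r)$, this lets conservativeness and the Chapman–Kolmogorov identity pass to the limit.

Finally, the same tail bound shows that $P_tg\to g$ pointwise as $t\to0$, for $g\in C_c(M)$. Hence $\langle P_tg,g\rangle\to\|g\|_2^2$. As $P_t$ is a contraction on $L^2$, it is strongly continuous. ∎

The next proposition uses the classical logarithmic-divergence argument. It includes the endpoints $p=\alpha/(\alpha-\beta)$ and $p=1+\beta/\alpha$ discussed in [FHS].

**Proposition 6.3.** *Let $X\in\mathcal X$.*

1. *If $(\alpha-\beta)p\le\alpha$, then every steady state is zero, and (1.1) has no solution on $(0,\infty)$ unless $f=0$ almost everywhere.*
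2. *If $p\le1+\beta/\alpha$, then there is no nonzero solution on $(0,\infty)$.*

*Proof.* Let $u$ be a solution on $(0,\infty)$. Apply Lemma 3.1 with $t=2r^\beta$, $h=r^\beta$ and $h'\uparrow t$. The lower bound on $k$ gives, for every $o\in M$,
$$\int_0^{2r^\beta}\!\!\int_{B(o,r)}u^p\le Cr^{-a}V(o,r). \tag{6.2}$$

Let $g\ge0$ be not almost everywhere zero, and choose $o$ with $\int_{B(o,1)}g>0$. Put $B_j=B(o,2^j)$ and $V_j=\mu(B_j)$. With constants now depending on $g$ and $o$, we have $V_j\le C2^{j\alpha}$ and
$$P_\tau g\ge cV_j^{-1}1_{B_j}\qquad\text{for }2^{(j-1)\beta}\le\tau\le2^{j\beta},\ j\ge1. \tag{6.3}$$

In part 1 the hypothesis reads $\alpha\le ap$. A counterexample would satisfy $u(t)\ge\int_0^tP_\tau g\,d\tau$, with $g=u^p$ for a steady state and $g=f$ otherwise. For $t\ge2^{J\beta}$, (6.3) gives $u(t)\ge c\sum_{j=1}^J2^{j\beta}V_j^{-1}1_{B_j}$. Hence
$$\int_{B_J}u^p(t)\,d\mu\ge c\sum_{j=1}^J2^{j\beta p}V_j^{1-p}\ge cJ.$$
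Now (6.2) with $r=2^J$ yields $cJ\le C2^{J(\alpha-ap)}\le C$. This is false for large $J$.

In part 2 the hypothesis reads $\alpha\le a$. After a time shift, a counterexample would satisfy $u(t)\ge P_tg$ for some such $g$. Then (6.2) and (6.3) give
$$cJ\le c\sum_{j=1}^J2^{j\beta}V_j^{1-p}\le C2^{J(\alpha-a)}\le C,$$
which is again false for large $J$. ∎

**Proof of Theorem C.** If $(\alpha-\beta)p\le\alpha$, then $p<p_S(\alpha,\beta)$, and Proposition 6.3 gives condition (a) for the admissible family $\mathcal X$. Theorem D then gives (1.3). This proves part 1.

Let $\alpha>\beta$ and $p_*=\alpha/(\alpha-\beta)$. Suppose that (a) fails for a sequence $p_n\downarrow p_*$. After rescaling, we have steady states $w_n\le2$ on normalized members $(X_n,o_n)$, with $w_n(o_n)=1$. Lemmas 6.2 and 3.3 give a nonzero steady state with exponent $p_*$, contrary to Proposition 6.3. So (a) holds for $1<p<p_0$, for some $p_0\in(p_*,p_S]$ depending only on $\mathcal X$. Theorem D gives part 2.

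For the last assertion, let $b=1/(p-1)$ and $w=(1+|x|^2)^{-b}$ on $\mathbb R^N$. A computation gives
$$-\Delta w=m\,w^p,\qquad m(x)=2b\,\frac{N+(N-2-2b)|x|^2}{1+|x|^2}.$$
If $p>N/(N-2)$, then $m$ lies between two positive constants. The operator $\mathcal L=m^{-1}\Delta$ on $L^2(m\,dx)$ then satisfies volume doubling and the Poincaré inequality. So it is conservative and has two-sided Gaussian bounds [SC]. The function $w$ is a bounded positive steady state for it. ∎

## 7. Proofs of Theorems A and B

We first note that a bounded steady state $w$ solves the elliptic equation weakly. Let $\varphi$ lie in the domain of $\mathcal L$, with $\varphi,\mathcal L\varphi\in L^1$. Pair (1.2) with $\varphi$, divide by $h$, and let $h\to0$. This gives
$$\int w\,\mathcal L\varphi\,d\mu+\int w^p\varphi\,d\mu=0. \tag{7.1}$$
If $k>0$ and $w\ne0$, then (1.2) also shows that $w>0$ everywhere.

### 7.1. The fractional Laplacian

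Take $\alpha=N$ and $\beta=\kappa=2s$. The kernel on $\mathbb R^N$ satisfies
$$k(t,x,y)\asymp\min\{t^{-N/(2s)},\ t|x-y|^{-N-2s}\}.$$
For a $C^{1,1}$ open set $\Omega$, let $\delta(x)=\operatorname{dist}(x,\Omega^c)$. Chen, Kim and Song [CKS] proved that, on each bounded time interval, the Dirichlet kernel satisfies
$$k_\Omega(t,x,y)\asymp\Big(1\wedge\frac{\delta(x)^s}{\sqrt t}\Big)\Big(1\wedge\frac{\delta(y)^s}{\sqrt t}\Big)k(t,x,y). \tag{7.2}$$
For a half-space this holds for all $t>0$, by scaling. Extending $k_\Omega$ by zero to the boundary makes $\overline\Omega$ a space in our sense.

Let $\mathcal X$ consist of $\mathbb R^N$, the closed half-space, and their rescalings. For part 2 of Theorem A, let $\mathcal Y=\{\overline\Omega\}$.

**Kernel conditions.** On $\mathcal X$, condition (V) is clear, and (U) follows from $k_\Omega\le k$. If $|x-y|>r$ and $t\le2r^{2s}$, the right side of (7.2) is comparable to
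$$\big(\sqrt t\wedge\delta(x)^s\big)\big(\sqrt t\wedge\delta(y)^s\big)\,|x-y|^{-N-2s},$$
with $\delta=\infty$ in the case of $\mathbb R^N$. This expression is nondecreasing in $t$. So (T) holds with $\Lambda=1$, for all $r$ on $\mathcal X$ and for $r\le1$ on $\mathcal Y$.

**Compactness.** Let $\Omega_n=(\Omega-o_n)/r_n$ with $o_n\in\overline\Omega$. Here either $\Omega$ is $\mathbb R^N$ or a half-space, or $\Omega$ is bounded and $C^{1,1}$ and $r_n\to0$. Along a subsequence, $\Omega_n$ converges to a set $\Omega_\infty$ that is $\mathbb R^N$ or a half-space. More precisely, each compact subset of $\Omega_\infty$ eventually lies in $\Omega_n$, and each compact subset of the exterior of $\Omega_\infty$ is eventually disjoint from $\overline{\Omega_n}$. The normalized measures converge as well.

It remains to show that the kernels converge at $(t_n,x_n,y_n)\to(t,x,y)$. If $x$ or $y$ lies on $\partial\Omega_\infty$, they tend to zero by the rescaled form of (7.2). Otherwise we use Hunt's formula
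$$k_\Omega(t,x,y)=k(t,x,y)-\mathbb E\big[k(t-\zeta,\,x+Y_\zeta,\,y);\ \zeta<t\big].$$
Here $Y$ is the isotropic $2s$-stable process started at $0$, and $\zeta$ is the exit time of $x+Y$ from $\Omega$. Let $\zeta_n$ be the exit time of $x_n+Y$ from $\Omega_n$, and $\zeta_\infty$ that of $x+Y$ from $\Omega_\infty$.

If $\Omega_\infty=\mathbb R^N$, then $\zeta_n\to\infty$. If $\Omega_\infty$ is a half-space, then almost surely the path stays in a compact subset of $\Omega_\infty$ before time $\zeta_\infty$ and then jumps into its exterior. This is because a symmetric stable process of index less than $2$ does not creep [B]. Hence $\zeta_n=\zeta_\infty$ for large $n$.

In both cases the integrands in Hunt's formula are uniformly bounded, since $y_n$ stays away from $\Omega_n^c$. Dominated convergence gives $k_{\Omega_n}(t_n,x_n,y_n)\to k_{\Omega_\infty}(t,x,y)$.

**Steady states.** We use two known results on bounded distributional solutions of $(-\Delta)^sw=w^p$.

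* On $\mathbb R^N$ there is no positive one for $1<p<p_S(N,2s)$ ([JLX]; see [FW, Theorem 1.3]).
* On a half-space, with $w=0$ outside, the only nonnegative one is zero for $1<p<p_S(N-1,2s)$ [FW, Theorem 1.2].

By (7.1), condition (a) holds for $1<p<p_S(N,2s)$. Theorem D now gives both parts of Theorem A. ∎

### 7.2. Ricci curvature bounded below

Let $\mathcal X$ be the family of $\mathrm{RCD}^*(0,N)$ spaces, including the one-point space. It contains the complete connected $N$-manifolds with $\mathrm{Ric}\ge0$ and is closed under rescaling. We use the following known facts.

1. Its members are conservative. They satisfy (V) with $\alpha=N$, and (G) with $\beta=\gamma=2$, with constants depending only on $N$ [JLZ]. They also satisfy $\operatorname{Lip}(P_tg)\le Ct^{-1/2}\|g\|_\infty$ [AGS].
2. If $0\le\lambda_n\to0$, a sequence of normalized pointed $\mathrm{RCD}^*(-\lambda_n,N)$ spaces has a subsequence converging to a member of $\mathcal X$ in the pointed measured Gromov–Hausdorff sense [GMS]. The heat kernels then converge in the sense of Section 2 [AHT].
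3. For $1<p<p_S(N,2)$, the equation $\Delta w+w^p=0$ has no positive bounded Lipschitz weak solution on an $\mathrm{RCD}^*(0,N)$ space. This is contained in Lu's extension [L] of the Gidas–Spruck theorem.

By facts 1 and 2 and Lemma 6.1, the family $\mathcal X$ is admissible. A nonzero bounded steady state would be positive and Lipschitz, by (1.2) and fact 1. It would be a weak solution by (7.1). Fact 3 excludes this; the one-point space is also covered by Proposition 6.3. So (a) holds, and Theorem D proves part 1 of Theorem B for $\lambda=0$.

For $\lambda>0$ we may rescale to $\lambda=1$. Let $\mathcal Y$ be the family of complete connected $N$-manifolds with $\mathrm{Ric}\ge-1$. These satisfy (V) for bounded radii and (G) for bounded times, uniformly, with $c_1=1/3$ and $c_2=1/5$ [LY, JLZ]. The computation in Lemma 6.1 therefore gives (T) for $r\le1$. By fact 2, the bound (2.1) applies, with $C=C(N,p)$. Scaling back gives the stated estimate.

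Finally, a nonnegative classical solution satisfies (1.2). By the maximum principle on an exhaustion of $M$, the right side of (1.2) is at most $u$. For a fixed initial time, the difference is a nonnegative solution of the heat equation with zero initial values. It vanishes by the uniqueness theorem of Li and Yau [LY].

### 7.3. The Heisenberg group

Give $\mathbb H^N$ its Carnot–Carathéodory distance and Haar measure. It is conservative, and satisfies (V) with $\alpha=2N+2$ and (G) with $\beta=\gamma=2$ [SC]. By dilations and left translations, all its normalized pointed rescalings are isomorphic. So its rescalings form an admissible family.

A nonzero bounded steady state would be positive, and smooth by (7.1) and subelliptic regularity. Ma and Ou [MO] proved that $\Delta_{\mathbb H}w+w^p=0$ has no positive classical solution on $\mathbb H^N$ for $1<p<p_S(2N+2,2)$. Hence (a) holds, and Theorem D completes the proof of Theorem B. ∎

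**Remark.** On a given fractal with $\alpha>\beta$, we do not determine the full range of $p$ for which (1.3) holds. Below $p_S$, Theorem D reduces that question to the existence of steady states on the space and its limits.
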